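\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{ltheorem}{Theorem}
\renewcommand{\theltheorem}{\Alph{ltheorem}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbf{Q}}\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Qp}{\QQ_p}\newcommand{\Zp}{\ZZ_p}\newcommand{\Cp}{\mathbf{C}_p}
\newcommand{\Qb}{\overline{\QQ}}\newcommand{\Af}{\mathbf{A}_{\mathrm f}}
\newcommand{\TT}{\mathbf{T}}\newcommand{\MM}{\mathbf{M}}\newcommand{\VV}{\mathbb{V}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\hO}{\widehat{\cO}}
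\newcommand{\cL}{\mathcal{L}}\newcommand{\cT}{\mathcal{T}}\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}\newcommand{\cI}{\mathcal{I}}\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}\newcommand{\cB}{\mathcal{B}}
\newcommand{\sA}{\mathscr{A}}\newcommand{\hA}{\widehat{\sA}}\newcommand{\sP}{\mathscr{P}}
\newcommand{\fz}{\mathfrak{z}}\newcommand{\fd}{\mathfrak{d}}\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fm}{\mathfrak{m}}\newcommand{\fn}{\mathfrak{n}}\newcommand{\fq}{\mathfrak{q}}
\newcommand{\lc}{\log\chi_{\mathrm{cyc}}}\newcommand{\hot}{\mathbin{\widehat\otimes}}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\GSp}{GSp}\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Sel}{Sel}
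\DeclareMathOperator{\Fr}{Fr}\DeclareMathOperator{\HT}{HT}\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\fin}{fin}\DeclareMathOperator{\sing}{sing}\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\dlog}{dlog}
\renewcommand{\le}{\leqslant}\renewcommand{\ge}{\geqslant}

\title{Selmer groups and twisted $L$-values of modular abelian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A/\QQ$ be a modular abelian surface which is either generic, or the Weil restriction of an elliptic curve over a quadratic field which is not a $\QQ$-curve. We compute the Selmer groups of $A$ from the central values of the Dirichlet twists of $L(A,s)$. The answer is given by analogues of Kurihara's numbers, and is valid in any analytic rank as long as these numbers do not all vanish. We obtain the corank of the $p^\infty$-Selmer group for every prime $p$, and its exact group structure whenever the Galois image at $p$ is large. Nothing is assumed about the reduction of $A$ at $p$ or about the eigenvariety. We also show that $L(A,\chi,1)\ne0$ forces the $\chi$-parts of the Mordell--Weil group and of the whole Tate--Shafarevich group to be finite. The main tool is an explicit reciprocity law for the Euler system of Loeffler--Skinner--Zerbes, proved directly in singular weight by means of the Hodge--Tate period map.
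\end{abstract}

\maketitle

\section{Introduction}

\subsection{Abelian surfaces}
According to the Birch--Swinnerton-Dyer conjecture, the rank of an abelian variety and the size of its Tate--Shafarevich group are encoded in its $L$-function. For an elliptic curve over $\QQ$, Kolyvagin \cite{Kol} and Kato \cite{Kato} showed that the Mordell--Weil and Tate--Shafarevich groups are finite when the central value is non-zero. Kurihara \cite{Kur} and Kim \cite{Kim} went on to recover the structure of the Selmer groups from the central values of Dirichlet twists. We prove theorems of both kinds for abelian surfaces $A/\QQ$ satisfying two conditions, which are in force throughout.
\begin{enumerate}[(a)]
\item Either $\End_{\Qb}(A)=\ZZ$, or $A=\Res_{K/\QQ}E$ for a quadratic field $K$ and a non-CM elliptic curve $E/K$ which is not $\Qb$-isogenous to its conjugate.
\item $A$ is modular: it corresponds to a globally generic cuspidal representation $\pi$ of $\GSp_4/\QQ$, with cuspidal transfer to $\GL_4$.
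\end{enumerate}

The closest earlier result is due to Loeffler and Zerbes \cite[Theorem A]{LZ}, who take $K$ imaginary. They prove that $A(\QQ)$ and $\Sha(A/\QQ)[p^\infty]$ are finite if $L(A,1)\neq0$, if some odd twist of $L(A,s)$ is non-zero at $s=1$, and if $p$ is a good ordinary prime with big Galois image at which $\pi$ is ``deformable''. The last is a smoothness condition on the eigenvariety. Radziwi{\l}{\l} and Yang \cite{RY} have since shown that the odd twist always exists. We remove all the conditions on $p$ from this theorem, and we go beyond finiteness to a formula for the Selmer group.

To state the formula, fix a prime $p$ and an embedding $\Qb\hookrightarrow\Cp$. Let $\Gamma=\Gal(\Qb/\QQ)$, with closed second derived subgroup $\Gamma''$. By Serre \cite{Ser72,Ser86}, the image of $\Gamma''$ on $T_pA$ is open in $\Sp_4$ or in $\SL_2\times\SL_2$, according to the case in (a). We call $p$ \emph{large} if it is odd and prime to the degree of some polarisation, and this image is the full group of $\Zp$-points. Almost all primes are large. Fix $\tau\in\Gamma''$ such that $T_pA/(\tau-1)$ has rank one, and is free if $p$ is large. Fix also a sufficiently large finite set of primes $S\ni p$.

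For $j\ge1$, let $\mathcal N_j$ be the set of square-free $m$ prime to $S$ whose prime factors $\ell$ satisfy:
\begin{itemize}
\item $\ell\equiv1\bmod p^j$, and the Frobenius at $\ell$ is conjugate to $\tau$ in $\Gal(\QQ(A[p^j])/\QQ)$;
\item $-1$, the primes in $S$, and the other prime factors of $m$ are $p^j$-th powers modulo $\ell$.
\end{itemize}
Suppose that $m\in\mathcal N_j$ has $i$ prime factors. Choosing a surjection $(\ZZ/\ell)^\times\to\ZZ/p^j$ for each of them, we regard characters $\psi$ of $(\ZZ/p^j)^i$ as Dirichlet characters. Define $\Theta_m(a)$ and $\delta_m$ by
\[
\sum_{a\in(\ZZ/p^j)^i}\Theta_m(a)\psi(a)=\frac{L^{(m)}(A,\psi,1)}{\Omega}\quad\text{for all $\psi$},
\qquad
\delta_m=\sum_a\Theta_m(a)\,a_1\cdots a_i \bmod p^j.
\]
Here $L^{(m)}$ omits the Euler factors at $m$, and $\Omega\in\mathbf C^\times$ is a period which makes all the $\Theta_m(a)$ algebraic and $p$-integral. We shall see that such a period exists. Finally, put
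\[
\partial_i=\lim_{j\to\infty}\ \min\{\min(j,v_p(\delta_m)) : m\in\mathcal N_j\text{ has $i$ prime factors}\}\in[0,\infty].
\]
The sequence is non-decreasing, and $\partial_0=v_p(L(A,1)/\Omega)$.

\begin{ltheorem}\label{thm:A}
Let $p$ be any prime, and let $r$ be the corank of $\Sel_{p^\infty}(A/\QQ)$. Then $\partial_i=\infty$ for $i<r$. Suppose that some $\partial_i$ is finite, as is the case when $L(A,1)\ne0$.
\begin{enumerate}[(i)]
\item We have $r=\min\{i:\partial_i<\infty\}$.
\item Suppose that $p$ is large, and let $r'$ be the least $i$ at which $\partial_i$ attains its minimum. Then $r'-r$ is even, and
\[
\Sel_{p^\infty}(A/\QQ)\cong(\Qp/\Zp)^r\oplus\bigoplus_{i=1}^{(r'-r)/2}(\ZZ/p^{e_i})^2,
\qquad 2e_i=\partial_{r+2i-2}-\partial_{r+2i}.
\]
\end{enumerate}
In particular, if $L(A,1)\ne0$ and $p$ is large, then
\[ v_p\bigl(\#\Sha(A/\QQ)[p^\infty]\bigr)=v_p\bigl(L(A,1)/\Omega\bigr)-\min_i\partial_i. \]
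\end{ltheorem}

\begin{remark}
We comment on the hypotheses, and on what is not proved.
\begin{itemize}
\item The reduction of $A$ at $p$ is arbitrary. Part (i) includes $p=2$ and primes for which $A[p]$ is reducible.
\item The theorem involves only differences of the $\partial_i$, so it is insensitive to the choice of $\Omega$. We do not compare $\Omega$ with the N\'eron period, so we do not obtain the Birch--Swinnerton-Dyer formula itself.
\item When $L(A,1)=0$ we cannot show that some $\partial_i$ is finite. For elliptic curves this is deduced from the Iwasawa main conjecture \cite{Kim}.
\item Condition (b) holds for a positive proportion of abelian surfaces \cite{BCGP}, for all $E$ when $K$ is real \cite{FLS}, and for all $E$ over infinitely many imaginary $K$ \cite{CN}. A proof for all imaginary $K$ is announced in \cite{OAI}; we do not use it.
\item Like \cite{LZ}, we rely on the endoscopic classification for $\GSp_4$ \cite{Art,GT}.
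\end{itemize}
\end{remark}

\subsection{Finiteness of the Tate--Shafarevich group}
Because the argument works at every prime, it controls the whole of $\Sha$. It also applies to twists, and gives the analogue of \cite[Corollary 14.3]{Kato}.

\begin{ltheorem}\label{thm:B}
Let $\chi$ be a Dirichlet character, of conductor $N_\chi$, with $L(A,\chi,1)\ne0$. Then the $\chi$-parts of $A(\QQ(\mu_{N_\chi}))$ and of $\Sha(A/\QQ(\mu_{N_\chi}))$ are finite. In particular, if $E/K$ is a modular curve as in (a) and $L(E/K,1)\ne0$, then $E(K)$ and $\Sha(E/K)$ are finite.
\end{ltheorem}

Here the $\chi$-part of a module means the $\chi$-eigenspace of its tensor product with $\ZZ[\chi]$.

\subsection{Outline of the argument}
As in \cite{LZ}, we use the Euler system of \cite{LSZ}, and express $L$-values as cup products with a class $\eta\in H^2(X,\omega(-D))$ on a Siegel threefold. The Euler system exists in regular weights, while $\pi$ has singular weight. In \cite{LZ} the two are joined by a Hida family. We use no such family.

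In \S\ref{sec:ERL} we move the support of $\eta$ with the Hodge--Tate period map, and turn it into a Galois-invariant $\Cp$-valued functional on \'etale cohomology. This functional sends the Euler system to the $L$-values. The construction is motivated by the treatment of singular weights in \cite{Pan,BCGP}.

The functional need not be a Hecke eigenvector, so it does not give an Euler system for $V_pA$. In \S\ref{sec:reg} we show instead that it is a limit of functionals on the cuspidal cohomology of regular weights. In \S\ref{sec:KS} we prove a determinantal identity between Kolyvagin derivatives at each regular-weight eigensystem, and pass it to the limit. We use the core-vertex method of Mazur and Rubin \cite{MR}, and the ultraprimes of Sweeting \cite{Swe} (see also \cite{LZultra}). Since we have little control of the Galois image over the Hecke algebra, we create Kolyvagin primes for the whole family by twisting it with auxiliary tame characters. Both theorems follow from the resulting identity, Theorem \ref{thm:key}.

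\section{Setup and notation}

Fix a Dirichlet character $\chi$, trivial for Theorem \ref{thm:A}. The set $S$ contains $2$, $p$, the bad primes of $A$ and $\chi$, and an auxiliary prime $c\nmid 6p$. Let $\Gamma_S$ be the maximal quotient of $\Gamma$ unramified outside $S\infty$. Let $L\subset\Cp$ be a sufficiently large finite extension of $\Qp$, with integers $\cO$ and uniformiser $\varpi$. The cyclotomic character $\chi_{\mathrm{cyc}}$ has Hodge--Tate weight $1$. Limits of sequences in compact spaces are taken along a fixed non-principal ultrafilter.

\subsection{Siegel threefolds}\label{ss:coeff}
Let $G=\GSp_4$ and $H=\GL_2\times_{\GL_1}\GL_2$. As in \cite{LSZ}, $H$ is the stabiliser of the planes $\langle e_1,e_4\rangle$ and $\langle e_2,e_3\rangle$. Let $Y/\QQ$ be the Siegel threefold of principal level $N$, where $N$ is supported on $S$ and divisible by $N_\chi$, and $n=v_p(N)\ge3$. Let $X$ be a smooth toroidal compactification with boundary $D$, let $X^*$ be the minimal compactification, and let $\omega$ be the determinant of the Hodge bundle. Representations of the level group $K_p$ at $p$ give \'etale sheaves on $Y$, the standard one giving the Tate module $\mathcal H$.

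Put $w_0=e_4\wedge e_3$. Let $\mathcal D$ be the affinoid of vectors $w=w_1\wedge w_2$ which span a Lagrangian plane and satisfy $w\equiv w_0\bmod p^{n-1}$, and let $\xi(w)$ be the $w_0$-coordinate. For $k\in\ZZ$, let
\[ \sA_k=\xi^k\,\Zp\langle t_1,t_2,t_3\rangle \]
be the module of analytic functions on $\mathcal D$ which are bounded by $1$ and homogeneous of degree $k$. Here the $p^{n-1}t_i$ are the usual coordinates on the Lagrangian Grassmannian. For $k\ge0$, let $\sP_k\subset\sA_k$ consist of the polynomials in $w$, and put $\cL_k=\Hom(\sP_k,\cO)(3)$. Two properties follow from the definitions:
\begin{itemize}
\item $K_p$ acts trivially on $\sA_k/p$ and on $\sP_k/p$;
\item $\sA_{-1}/p^s$ is the increasing union of the $\sP_k/p^s$ with $k\equiv-1\bmod p^s$, since $\xi^{k+1}\equiv1\bmod p^s$ for these $k$.
\end{itemize}

\subsection{Hecke operators and Galois representations}\label{ss:hecke}
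Let $\TT$ be the profinite completion of the $\cO$-algebra of spherical Hecke operators away from $S$. Let $Q_\ell\in\TT[X]$ be the monic spin Hecke polynomial at $\ell$. We normalise it so that the Eichler--Shimura relation reads $Q_\ell(\Fr_\ell)=0$ on $H^*(Y_{\Qb},\ZZ/p^s(3))$, at every level at $p$, with $\Fr_\ell$ an arithmetic Frobenius \cite[VII.4]{FC}; see also \cite[Theorem III]{DHKZ}.

We recall the following from \cite{Wei,Art,GT}, as summarised in \cite[\S10]{LSZ}. For $k\ge1$, each eigensystem $x$ in $H^3(Y_{\Qb},\cL_k)[1/p]$ has a semisimple four-dimensional representation $V_x$ of $\Gamma_S$, with Frobenius polynomials $x(Q_\ell)$. Call $x$ \emph{good} if $V_x$ is absolutely irreducible. A good $x$ is cuspidal of general type and occurs only in degree $3$. Its generalised eigenspace is an eigenspace, and is a sum of copies of $V_x$. Moreover $V_x$ is pure of weight $-2k-3$ and de Rham with weights $0,k+1,k+2,2k+3$. Complex conjugation has trace $0$ on $V_x$, and $x(Q_\ell(0))=\ell^{4k+6}$ for $\ell\equiv1\bmod N$.

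\subsection{Eisenstein classes}
For a Schwartz function $\phi$ on $\Af^2$, let $E_\phi$ be the weight one Eisenstein series $\frac1{2\pi i}\sum\phi(a,b)(az+b)^{-1}$, defined by Hecke summation. It satisfies $E_{\phi(a^{-1}\cdot)}=a^{-1}E_\phi$ for $a\in\QQ_{>0}$. We call $\phi=\phi_p\phi_c\phi^{pc}$ \emph{adapted} if $\phi^{pc}$ is $\ZZ$-valued and supported on integral vectors, and
\[ \phi_p=\ch\bigl((0,1)+p^n\Zp^2\bigr),\qquad \phi_c=c^2\ch(\ZZ_c^2)-\ch(c^{-1}\ZZ_c^2). \]
An adapted function is an integral combination of functions which, away from $c$, are characteristic functions of cosets $v+M\widehat\ZZ^2$ with $v_p(M)=n$ and $c\nmid M$. Such a coset gives a torsion section $t=v/M$ of the universal elliptic curve. The corresponding Eisenstein series is $\pm M^{-1}(\dlog\vartheta)(t)$, where $\vartheta={}_c\theta$ is the theta function of \cite[\S\S1, 3]{Kato}.

The Kummer classes of the units $\vartheta(t_a)$, with $p^at_a=t$, are norm-compatible in $a$. Using $(t_a)_a\mapsto(Mt_a)_a$, they define the Eisenstein--Iwasawa class $\cE_\phi$. It lies in $H^1$ of the modular curve, with coefficients in the $\Zp(1)$-valued measures on the subset $(0,1)+p^n\Zp^2$ of the Tate module. Its $k$-th moment is the \'etale realisation of Beilinson's motivic Eisenstein class for $\phi$ \cite{Kings}, \cite[\S9]{LSZ}.

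\section{Test data}

\subsection{Cycles and their periods}
Up to a twist by the norm, the finite part of $\pi\otimes\chi$ occurs in $\varinjlim H^2(X,\omega(-D))$. Let $\eta$ be a vector in it, defined over a number field inside $L$.

A \emph{datum} $(\phi_1,\phi_2,g,W)$ consists of two adapted functions, an element $g\in G(\Af^p)$, and a level $W\subset H(\Af)$. We require that $W_p=H\cap K_p$, that $W$ fix the cosets occurring in the $\phi_i$, and that $g$ define a finite map $\iota:Z=Y_H(W)\to Y$. Then $\iota^*\mathcal H$ is the sum of the Tate modules of two elliptic curves, and $\iota^*\omega=\omega_1\otimes\omega_2$. Integrating polynomials in $w_1\wedge w_2$, and using Serre duality on a compactification $\bar Z$ of $Z$, we obtain
\[
z_k=\iota_*(\cE_{\phi_1}\cup\cE_{\phi_2})\in H^4(Y,\cL_k),\qquad
\theta=\operatorname{Tr}_{\bar Z}\bigl(\iota^*\eta\cup(E_{\phi_1}\boxtimes E_{\phi_2})\bigr).
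\]
The period $\theta$ also makes sense for functions which are not adapted.

A \emph{cycle} $\fz$ is a formal $\cO$-linear combination of data, each equipped with a component of $Z_{\Qp}$. It has classes $z_k(\fz)\in H^4(Y_{\Qp},\cL_k)$ and a period $\theta(\fz)\in L$. Pulling $\iota$ back along a Hecke correspondence $T$ gives a cycle $T\fz$, with
\[ z_k(T\fz)=Tz_k(\fz),\qquad \theta(T\fz)=\wp(T)\theta(\fz). \]
Here $\wp:\TT\to\cO$ is the system of eigenvalues of the transposed operators on $\eta$.

\subsection{The Euler system}
Fix $\phi_1,\phi_2,W$ at the primes in $S$, and let $m$ be square-free and prime to $S$. Take unramified data away from $mS$. At $\ell\mid m$, following \cite[\S8.4]{LSZ}, take $\phi_{i,\ell}=\ch((0,1)+\ell^2\ZZ_\ell^2)$, and let $W_\ell$ consist of the elements of $H(\ZZ_\ell)$ which fix these functions and have determinant $1$ modulo $\ell$. Put $g_\ell=1+\ell^{-1}(E_{13}+E_{24})\in G(\QQ_\ell)$, where the $E_{ij}$ are elementary matrices, and
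\[ \fz_m=\frac1m\sum_{d\mid m}\mu(d)\,\Bigl(\phi_1,\phi_2,\prod_{\ell\mid d}g_\ell,W\Bigr). \]
The determinant makes $Z$ a variety over $\QQ(\mu_m)$. So $\fz_m$ has classes over $\QQ(\mu_m)$, and a period $\theta_m\in\QQ(\mu_m)\otimes L$. If $p$ splits completely in a subfield of $\QQ(\mu_m)$, each embedding of that subfield in $\Qp$ cuts out a cycle from $\fz_m$.

\begin{theorem}[Loeffler--Skinner--Zerbes]\label{thm:LSZ}
Let $x$ be good, and fix a projection from its eigenspace to $V_x$. The resulting classes $z_{m,x}\in H^1(\QQ(\mu_m),V_x)$ come from a lattice independent of $m$. They satisfy
\[ \operatorname{cores}(z_{m\ell,x})=P_\ell(\Fr_\ell^{-1})z_{m,x},\qquad P_\ell(X)=\det(1-\ell^{-1}X\Fr_\ell\mid V_x), \]
and they lie in $H^1_{\mathrm g}$ at the primes above $p$.
\end{theorem}

These are the classes of \cite[\S10]{LSZ} with $(a,b,q,r)=(k,0,0,0)$. The norm relation is proved there by a local argument at $\ell$, which does not involve the data at $S$. The last assertion holds because the classes are motivic \cite[Theorem B]{NN}. It implies that their localisations at $p$ vanish in the cohomology of $V_x\otimes\Cp$.

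\subsection{The interpolation formula}

\begin{proposition}\label{prop:interp}
If $S$ is large enough, there is a non-zero trilinear form $\cZ(\eta,\phi_1,\phi_2)$ in the data at $S$ with the following property. For every character $\psi$ of $(\ZZ/m)^\times$ which is trivial on $-1$ and on the primes in $S$,
\[
\sum_{\sigma}\psi(\sigma)^{-1}\sigma(\theta_m)=\cZ\cdot\psi(u_m)\,L^{(m)}(A,\chi\psi^{\pm1},1),\qquad
u_m=\prod_{\ell\mid m}\frac1\ell\sum_{a\in(\ZZ/\ell)^\times}(1-e^{2\pi ia/\ell})[a]^{\pm1}.
\]
The form $\cZ$ is $H(\QQ_S)$-invariant up to a character. For a positive $S$-unit $a$, replacing $\phi_i$ by $\phi_i(a^{-1}\cdot)$ multiplies it by $a^{-1}$.
\end{proposition}

The two signs depend only on conventions, and will play no role.

\begin{proof}
By \cite{Har}, the left side is $\operatorname{vol}(W)^{-1}$ times the integral over $H$ of a cusp form in $\pi\otimes\chi\psi^{\pm1}$ against the two Eisenstein series, up to a non-zero constant. Decompose the Eisenstein series according to their central characters. The terms which contribute are indexed by an odd Dirichlet character $\chi'$. Each unfolds to an Euler product, whose unramified factors are those of $L(A,\chi\psi^{\pm1},1)L(A,\chi\chi',1)$ \cite[\S\S8--10]{LPSZ}.

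At $\ell\mid m$, write the local integral in terms of the split Bessel function $\mathsf B$ of the spherical vector. Our choice of $\phi_{i,\ell}$ restricts the integral to the elements $d(a)=\operatorname{diag}(a,a,1,1)$. The operator $1-g_\ell$ multiplies $\mathsf B(d(a))$ by $1-e_\ell(a/\ell)$, where $e_\ell$ is the standard additive character. Since $\mathsf B(d(a))=0$ for $a\notin\ZZ_\ell$, only units contribute. So the local factor is $\mathsf B(1)$ times the $\ell$-factor of $\psi(u_m)$. Now $\mathsf B(1)$ is the Euler factor of $L(A,\chi\chi',1)$ if $\chi'$ is unramified at $\ell$, and is zero otherwise.

As $\psi$ is trivial at $S\infty$, this proves the formula. The form $\cZ$ is the sum, over $\chi'$ unramified outside $S$, of $L(A,\chi\chi',1)$ times the normalised local integrals at $S\infty$. Its transformation laws are those of these integrals.

By \cite{RY}, a cuspidal representation of $\GL_4/\QQ$ has non-zero central value after twisting by infinitely many odd characters. So we may choose $\chi'$ with $L(A,\chi\chi',1)\ne0$, and include its conductor in $S$. Choosing the $\phi_i$ to be eigenfunctions for the scalars isolates this term. The normalised integral at a finite place is not identically zero \cite[Theorem 8.8]{LPSZ}. The Archimedean integral is non-zero by Moriyama's formula, which covers our limit of discrete series; see \cite[Proposition 3.3.3 and Theorem 6.3.2]{LZ}.
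\end{proof}

\subsection{The data at $p$}

\begin{lemma}\label{lem:data}
We can choose $\eta$ and the data away from $p$ so that, for all large $n$, the $\phi_i$ are adapted and $\cZ\ne0$. If $L(A,\chi,1)\ne0$, then for almost all $p$ we can also arrange that $\theta_m/\theta_1$ is $p$-integral for every $m$.
\end{lemma}

\begin{proof}
Start with rational-valued $\phi_i$, unramified at $c$, for which $\cZ\ne0$. After scaling, they are supported on integral vectors. For a prime $q$, let $[q]$ rescale the components away from $q$ by $q$; this operator has finite order on each function. Inserting the adapted component at $c$ has the same effect on $\cZ$ as applying $c^2-c[c]$, which is invertible. So we may insert it, and clear denominators.

If $[p]^a$ fixes $\phi_i$, replacing $\phi_{i,p}$ by $\phi_{i,p}-\phi_{i,p}(p^{-a}\cdot)$ multiplies $\cZ$ by $1-p^{-a}$. Hence $\cZ$ is non-zero as a distribution on $(\Qp^2\setminus0)^2$. This distribution is invariant under an open subgroup of $\SL_2(\Qp)^2$, so it has a locally constant density. After translating $\eta$, the density is non-zero at $((0,1),(0,1))$. This proves the first claim.

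For the second, fix data at a finite set $S_0\ni c$, adapted at $c$, whose period $\theta^\circ$ is non-zero. For almost all $p\notin S_0$, the period $\theta^\circ$ is a $p$-unit and $\eta$ extends to the smooth $\ZZ_{(p)}$-model of $X$. Let $\phi_{\mathrm{prim}}$ be the characteristic function of the primitive vectors in $\Zp^2$. Since $H(\Zp)$ fixes $\eta$ and acts transitively on pairs of primitive vectors, replacing the adapted $\phi_{i,p}$ by $\phi_{\mathrm{prim}}$, and $W_p$ by $H(\Zp)$, changes $\theta_m$ by a non-zero factor independent of $m$. We have
\[ pE_{\phi^p\otimes\phi_{\mathrm{prim}}}=pE_{\phi^p\otimes\ch(\Zp^2)}-E_{\phi^p(p\,\cdot)\otimes\ch(\Zp^2)}. \]
Both series on the right are $p$-integral, of level prime to $p$. The maps $\iota$ extend to smooth compactifications over $\ZZ_{(p)}[\mu_m]$, so Serre duality over this ring shows that $p^2\theta_m$ is $p$-integral. Choose $\phi_i^p$ so that $\phi_i^p(p\,\cdot)$ is the function fixed at the start. Then $p^2\theta_1\equiv\theta^\circ\bmod p$, so $p^2\theta_1$ is a unit.
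\end{proof}

\section{The explicit reciprocity law}\label{sec:ERL}

\subsection{Statement}
We write $\AJ$ for the map from geometrically trivial classes in $H^4(Y_{\Qp},-)$ to $H^1(\Qp,H^3(Y_{\Qb},-))$.

\begin{theorem}\label{thm:ERL}
Let $n$ be sufficiently large. There are a finite extension $F/L$ and an integer $a\ge0$ such that $p^a\theta(\fz)\in\cO$ for every cycle $\fz$, and such that the following holds. For each $s\ge1$ there are a positive integer $k=k(s)\equiv-1\bmod p^s$ and an $\cO$-linear, $\Gal(\bar F/F)$-equivariant map
\[ \lambda_s:H^3(Y_{\Qb},\cL_k/p^s)\longrightarrow\cO_{\Cp}/p^s \]
satisfying
\[ \lambda_s\bigl(\AJ z_k(\fz)\bigr)=p^a\theta(\fz)\lc\quad\text{in }H^1(F,\cO_{\Cp}/p^s) \]
whenever $z_k(\fz)\bmod p^s$ is geometrically trivial.
\end{theorem}

In this section varieties are regarded as adic spaces over $F$, and $\nu$ is the projection from the pro-\'etale to the \'etale site. On a smooth space,
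\begin{equation}\label{eq:nu}
R^i\nu_*\hO(i)=\Omega^i,\qquad R^{i+1}\nu_*\hO(i)=\Omega^i\cdot\lc,
\end{equation}
and the other direct images of $\hO(i)$ vanish \cite[Proposition 6.16]{Sch13}.

\subsection{Moving the support of $\eta$}
The Hodge--Tate sequence of the universal abelian surface is
\[ 0\to h\to\mathcal H\otimes\hO\to\Lie^\vee\otimes\hO\to0,\qquad h=\Lie\otimes\hO(1). \]
Its exterior square gives $\HT:\wedge^2\mathcal H\otimes\hO\to\omega\otimes\hO$, and
\begin{equation}\label{eq:middle}
\ker(\HT)/\wedge^2h=\End(\Lie)\otimes\hO(1).
\end{equation}

Let $\mathsf{Fl}$ be the Lagrangian Grassmannian in characteristic $p$, a projective threefold. The Hodge--Tate period map followed by reduction gives a continuous map $\rho:X^*\to\mathsf{Fl}$. It is defined at finite level because $K_p$ acts trivially on $\mathsf{Fl}$. The preimage of an affine open set is affinoid for large $n$. At infinite level it is affinoid perfectoid, and the functions of finite level are dense. This is \cite[Theorem 4.1.1]{Sch15} for the standard affine cover. The general case follows, because affineness of the map from the resulting formal model is local on $\mathsf{Fl}$.

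Let $\mathsf L\subset\mathsf{Fl}$ be the locus of planes which contain a non-zero $\mathbf F_p$-rational vector. It is a finite union of lines. Let $\mathsf I$ be the divisor of planes which meet the plane $w_0$. Enlarging $F$, choose two hypersurface sections which meet in a curve $\mathsf C$, with $\mathsf C\cap\mathsf L$ empty and $\mathsf C\cap\mathsf I$ finite. Choose a third which contains $\mathsf L$ and avoids $\mathsf C\cap\mathsf I$, and let $\mathsf U$ be its affine complement. Put
\[ \Sigma=\rho^{-1}(\mathsf C),\qquad U_1=\rho^{-1}(\mathsf U),\qquad U_2=\rho^{-1}(\mathsf{Fl}\setminus(\mathsf I\cup\mathsf L)),\qquad U=U_1\cup U_2. \]
Then $U$ is a quasi-compact open neighbourhood of the closed set $\Sigma$. At a point of bad reduction, the toric part gives a rational line in $h$. So $U$ contains no such point, and being open it avoids the boundary.

The complement of $\Sigma$ in $X^*$ is a union of two affinoids. The higher direct images of $\omega(-D)$ on $X^*$ vanish by Grauert--Riemenschneider, as $\Omega_X^3=\omega^3(-D)$. Hence $H^2(X\setminus\Sigma,\omega(-D))=0$, and $\eta$ lifts to a class
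\[ \tilde\eta\in H^2_\Sigma(U,\omega). \]

\subsection{A logarithmic class}\label{ss:log}
Put $\hA_k=\sA_k\hot\hO$. Linear forms on $\wedge^2\mathcal H\otimes\hO$ give sections of $\hA_1$; in particular $\HT$ is a section of $\hA_1\otimes\omega$. It is non-zero on each fibre, so there is an exact sequence
\[ 0\to\hA_{-1}\otimes\omega^{-1}\xrightarrow{\ \HT\ }\hA_0\to\mathscr Q\to0. \]
On $U_2$ we have $\HT(w)/\HT(w_0)\equiv1\bmod p^2$ for $w\in\mathcal D$. So $\mathscr Q$ vanishes on $U_2$.

At infinite level, the Weil pairing gives a basis $\varepsilon$ of $\Zp(1)$. Call a local section of $\hA_1(1)$ \emph{close} if its ratio with $\xi\varepsilon$ is congruent to $1$ modulo $p^2$. This condition is $K_p$-invariant, so the close sections form a multiplicative torsor. Its logarithm is a class $\beta\in H^1(U,\hA_0)$.

On $U_2$ we can \'etale-locally approximate $\HT(w_0)$ by a basis $\varsigma$ of $\omega$, and then $\varepsilon\HT/\varsigma$ is close. Fixing the sign of $\beta$ suitably, we conclude that
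\begin{equation}\label{eq:beta}
\beta=\lc\quad\text{\'etale-locally on $U_2$.}
\end{equation}

\begin{lemma}\label{lem:b}
For large $n$ there is a class $b\in H^1(U,\hA_{-1}\otimes\omega^{-1})$ with $\HT\cdot\, b=\beta$.
\end{lemma}

\begin{proof}
On $U_1$ the vector $w_0$ is nowhere in the line $\wedge^2h$, since the plane $w_0$ lies in $\mathsf L$. So on the affinoid perfectoid cover of $U_1$ there is a linear form $\tilde y:\wedge^2\mathcal H\otimes\hO\to\hO(1)$ which kills $\wedge^2h$ and sends $w_0$ to $\varepsilon$. By \eqref{eq:middle}, its restriction to $\ker(\HT)$ is a section $y$ of $\End(\Lie)^\vee\otimes\hO$, with no Tate twist. After a small perturbation of $\tilde y$, this section is defined at finite level. Now take $n$ so large that $y$ is $K_p$-invariant and $\tilde y$ is close on $\mathcal D$.

Two close linear forms which extend $y$ differ by a multiple of $\HT$, and so do their logarithms. Thus $y$ trivialises the image of $\beta$ in $H^1(U_1,\mathscr Q)$. This trivialisation extends to $U$, because $\mathscr Q$ vanishes on $U_2$.
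\end{proof}

\subsection{The Eisenstein class in weight one}
Let $\HT_1$ be the Hodge--Tate map of the universal elliptic curve. Consider the locus in the modular curve where the reduction of $\ker\HT_1$ does not contain $(0,1)$. There $\HT_1^{-1}$ can be integrated against $\cE_\phi$, giving a class in $H^1(\omega_1^{-1}\otimes\hO(1))$. By \eqref{eq:nu} this class defines a section of $\omega_1^{-1}\otimes\Omega^1=\omega_1$.

\begin{lemma}\label{lem:eis}
This section is $\pm E_\phi$, with a universal sign.
\end{lemma}

\begin{proof}
We first extend the section to the whole open modular curve. Repeat \S\ref{ss:log} for the elliptic curve, with $\ker\HT_1=\omega_1^{-1}\otimes\hO(1)$ in place of \eqref{eq:middle}. \'Etale-locally there is a section $y$ of $\omega_1$ with a close extension: approximate the restriction of $\xi\varepsilon$. So $b$ is defined locally. Let $y'$ be another choice. Near any point in the support of $\mathscr Q$, the two trivialisations differ by the function $\log(y'/y)$ on the curve, which lifts to $\hA_0$. The local classes therefore glue to a global section of $R^1\nu_*(\hA_{-1}\otimes\omega_1^{-1})$. Pairing it with $\cE_\phi$ gives a global section of $\omega_1\cdot\lc$. By \eqref{eq:beta}, this is the required extension.

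By analytic continuation, it suffices to compute on an annulus around one cusp of each component. We may assume that $\phi$ comes from one coset, and choose a cusp at which $t=\zeta q^{u_0/M}$ with $p\nmid u_0$. Write $t_a=\zeta'q^{u/Mp^a}$ with $u\in\ZZ$. On the corresponding open subset of the Tate module we have $\HT_1\equiv\pm u\,dz/z\bmod p^a$. So in the basis $dz/z$ our class has coefficients in $\Zp(1)$. Modulo $p^a$, it is the sum over $u$ of $\pm u^{-1}$ times the Kummer class of $\prod_{\zeta'}\vartheta(t_a)$.

Under \eqref{eq:nu}, the Kummer class of a unit maps to its logarithmic derivative, and
\[ \frac{\dlog\vartheta(t_a)}{\dlog q}=\frac{u}{Mp^a}\,(z\partial_z\log\vartheta)(t_a)+(q\partial_q\log\vartheta)(t_a). \]
The last term is a series in $t_a^{\pm1}$ and $q$ with integer coefficients, so its sum over the $p^a$ values of $\zeta'$ is divisible by $p^a$. The norm-compatibility of $\vartheta$ gives $\sum_{t_a}(z\partial_z\log\vartheta)(t_a)=p^a(z\partial_z\log\vartheta)(t)$. Letting $a\to\infty$, we obtain $\pm M^{-1}(z\partial_z\log\vartheta)(t)$, as required.
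\end{proof}

\subsection{Proof of Theorem \ref{thm:ERL}}
Put $\Lambda=\tilde\eta\cup b\in H^3_\Sigma(U,\hA_{-1})$, and let $\iota:Z\to Y$ be a component of a datum. On $Z$ the plane $h$ is the sum of the Hodge--Tate lines of the two elliptic curves. On $\iota^{-1}(U)$ neither line has rational reduction. Hence $\iota^{-1}(U)=\iota^{-1}(U_2)$, and on this set $b=\beta/\HT$, with $\HT(w_1\wedge w_2)=\HT_1(w_1)\HT_1(w_2)$. By \eqref{eq:beta} and Lemma \ref{lem:eis}, the image of $\iota^*b\cup\cE_{\phi_1}\cup\cE_{\phi_2}$ in $R^3\nu_*(\omega^{-1}\otimes\hO(2))$ is $\pm(E_{\phi_1}\boxtimes E_{\phi_2})\lc$.

By \eqref{eq:nu} we have $H^5(\bar Z,\hO(2))=H^2(\bar Z,\Omega^2)\cdot\lc$. Under this identification the \'etale and coherent traces agree up to a universal sign \cite{LLZ}. Therefore
\begin{equation}\label{eq:trace}
\operatorname{Tr}\bigl(\iota^*\Lambda\cup\cE_{\phi_1}\cup\cE_{\phi_2}\bigr)=\pm\theta\cdot\lc\quad\text{in }H^1(F,\Cp).
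\end{equation}

Since $U$ and $U\setminus\Sigma$ are quasi-compact, a multiple of $\Lambda$ lifts to a class with coefficients in $\sA_{-1}\hot\hO^+$. By Tate, $H^1(F,\cO_{\Cp})$ has bounded torsion, and its image in $F\cdot\lc$ is a lattice. So the periods of cycles have bounded denominators, and a fixed multiple of \eqref{eq:trace} holds in $H^1(F,\cO_{\Cp})$.

Reduce this lift modulo $p^s$ and extend it by zero to $X$. The primitive comparison theorem for constructible sheaves \cite[Theorem 3.13]{SchCDM} identifies the cohomology of $X$ with these coefficients, up to almost isomorphism, with compactly supported \'etale cohomology tensored with $\cO_{\Cp}/p^s$. After multiplying by $p$ we thus get a class in
\[ H^3\bigl(F,\ R\Gamma_c(Y_{\Qb},\sA_{-1}/p^s)\otimes\cO_{\Cp}/p^s\bigr). \]
This group commutes with filtered colimits of coefficients. By \S\ref{ss:coeff}, the class comes from $\sP_k/p^s$ for some positive $k\equiv-1\bmod p^s$. Its image in $H^0(F,H^3_c\otimes\cO_{\Cp}/p^s)$ defines $\lambda_s$, by Poincar\'e duality.

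By the projection formula, the pairing of this class with $z_k(\fz)$ is the reduction of the fixed multiple of \eqref{eq:trace}. If $z_k(\fz)$ is geometrically trivial, the same pairing is $\pm\lambda_s(\AJ z_k(\fz))$, because the Hochschild--Serre spectral sequence is multiplicative. Adjusting the sign of $\lambda_s$ completes the proof.\qed

\medskip
We now fix $n$ and the data as in Lemma \ref{lem:data} and Theorem \ref{thm:ERL}.

\section{Passage to regular weights}\label{sec:reg}

For $g\in\Gamma_S$, choose a sequence of primes whose Frobenius classes tend to $g$, and let $Q_g\in\TT[X]$ be the limit of their Hecke polynomials. Write $\tr(g)$ for the negative of its $X^3$-coefficient. Then $\wp(Q_g)$ is the characteristic polynomial of $g$ on
\[ V=V_pA\otimes\chi^{\pm1}\otimes L(i), \]
where the sign and the integer $i$ depend on conventions. We check in \S\ref{ss:aff} that $i=0$.

\subsection{Killing the torsion}

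\begin{proposition}\label{prop:kill}
There is $t\in\TT$ with $\wp(t)\ne0$ which, for every sheaf $\cF=\cL_k/p^s$, kills $H^2(Y_{\Qb},\cF)$, $H^4(Y_{\Qb},\cF)$, and the cokernel of $H^3_c(Y_{\Qb},\cF)\to H^3(Y_{\Qb},\cF)$.
\end{proposition}

\begin{proof}
Let $\mathcal G$ be the Zariski closure of $\Gamma_S$ in $\GL(V)$. It is $\GSp_4$ or $H\rtimes\ZZ/2$. Choose a finitely generated free group $\Pi$ and a map $\Pi\to\Gamma_S$ with dense image in $\mathcal G$. Let $\cI\subset\cO[\Pi]$ be the ideal of elements which vanish in every tensor product of two $2$-dimensional representations of $\Pi$ over $\Qb_p$. Call a family of modules \emph{small} if one power of $\cI$ kills them all. This property is stable under subquotients, extensions, duals and twists.

\emph{Step 1: the modules in the statement are small.} The $\Zp$-cohomology of a modular curve, with or without compact support, is torsion-free. Its rational cohomology has a two-step filtration whose graded pieces are sums of representations of dimension at most $2$. So the cohomology of modular curves and of the surfaces $Y_H$ is small, for constant coefficients and all levels. By Hochschild--Serre, the same holds for coefficients in any finite representation of the level group at $p$.

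The boundary strata of $X^*$ are modular curves and spectra of cyclotomic fields. By Pink \cite{Pink}, the higher direct images of $\cF$ restrict on them to sheaves of the kind just considered. So the boundary cohomology of $Y$ is small.

The locus in $Y$ of products of polarised elliptic curves is a disjoint union of surfaces $Y_H$. Its complement is the non-vanishing locus of Igusa's cusp form $\chi_{10}$, and is therefore affine. By Artin vanishing, $H^2_c(Y_{\Qb},\cF)$ injects into $H^2_c$ of the product locus, so it is small. The same applies to $\cF^\vee$. Poincar\'e duality and the boundary exact sequence now give the claim.

\emph{Step 2: $\cI$ does not kill $V$.} The tensor products in question take values in $\operatorname{GSO}_4$. The irreducible representation $V$ does not, since neither $\Sp_4$ nor the block-diagonal $\SL_2\times\SL_2$ is conjugate to a subgroup of $\operatorname{SO}_4$. The map from the $\operatorname{GSO}_4$-character variety of $\Pi$ to its $\GL_4$-character variety is finite \cite{Vin}. So some polynomial $\Phi$ in the traces vanishes on all the tensor products, but not on $V$.

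As $\Pi$ spans $\End(V)$, some Capelli element
\[ C(x_1,\dots,x_{16})=\sum_\sigma\operatorname{sgn}(\sigma)\,y_0x_{\sigma(1)}y_1\cdots x_{\sigma(16)}y_{16},\qquad x_i,y_i\in\Pi, \]
is non-zero on $V$. In any four-dimensional representation we have $\sum_iC(\dots,gx_i,\dots)=4\tr(g)C$, because $C$ is alternating and multilinear. Iterating this identity, which is due to Razmyslov, gives an element of $L[\Pi]$ which acts as $\Phi C$ in every such representation. A multiple of it lies in $\cI$ and is non-zero on $V$.

\emph{Step 3.} By the Eichler--Shimura relation and Hochschild--Serre, $Q_g(g)^5$ kills our modules. So, for some $e$, they are modules over
\[ \mathcal R=\TT[\Pi]/\bigl(\cI^e,\ Q_g(g)^5: g\in\Pi\bigr). \]
This finitely generated $\TT$-algebra satisfies the $e$-th power of the standard identity of $4\times4$ matrices, and every word in its generators is integral over $\TT$. By Shirshov's theorem \cite[\S4.2]{Row}, it is finite over $\TT$. By Nakayama's lemma, it remains to prove that $\mathcal R\otimes_{\wp}\Qb_p=0$.

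Suppose that this algebra has a simple module $V'$. We argue as in \cite{Nek}. The Zariski closure of $\Pi$ in $\GL(V)\times\GL(V')$ maps onto $\mathcal G$. The eigenvalues of each of its elements on $V'$ are among those on $V$. So the kernel is a normal unipotent subgroup, and acts trivially on $V'$. Thus $V'$ is an irreducible representation of $\mathcal G$ whose weights are weights of $V$. For both possibilities for $\mathcal G$ this forces $V'\cong V$. But $\cI$ kills $V'$, contradicting Step 2.
\end{proof}

\subsection{The limit functional}
Choose $g_1,\dots,g_{16}\in\Gamma_S$ which give a basis of $\End(V)$, and put $f_0=\det(\tr(g_ig_j))\in\TT$. Then $\wp(f_0)\ne0$, and $f_0$ vanishes at every eigensystem which is not good.

Let $M_k$ be the image of $H^3(Y_{\Qb},\cL_k)$ in the sum of the good eigenspaces. The kernel of the map to $M_k$ is killed by $t^2f_0$. Indeed, $t$ moves it into the interior cohomology, which is rationally a semisimple Hecke module. Then $f_0$ moves it into the torsion, which is a quotient of some $H^2(Y_{\Qb},\cL_k/p^s)$.

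Put $\MM=\prod_sM_{k(s)}$. For a cycle $\fz$, let $y(\fz)\in H^1(\Qp,\MM)$ be the class with components $\AJ(tz_{k(s)}(\fz))$. We extend $y$ and $\theta$ to $\TT$-linear combinations of cycles, using $\wp$ for the latter.

\begin{proposition}\label{prop:lambda}
There is an $\cO$-linear map $\lambda:H^1(\Qp,\MM)\to L$, with bounded image, such that:
\begin{enumerate}[(i)]
\item $\lambda(\lim_jy(\fz_j))=\lim_j\theta(\fz_j)$ for every sequence $\fz_j$ of $\TT$-linear combinations of cycles;
\item if $\varphi:\mathcal M\to\MM$ is a map from a $p$-adically complete Galois module, and $u\in H^1(\Qp,\mathcal M)$ vanishes in $H^1(\Qp,\mathcal M\hot\cO_{\Cp})$, then $\lambda(\varphi_*u)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Tate's result quoted above, the annihilator in $\cO$ of $\lc\in H^1(F,\cO_{\Cp}/p^s)$ lies in $p^{s-e}\cO$, with $e$ independent of $s$. As $\cO/p^s$ is self-injective, there is an $\cO$-linear map $\operatorname{inv}_s$ from this group to $\cO/p^s$ which sends $\lc$ to $p^e$. The map $\lambda_s\circ t^2f_0$ factors through $M_{k(s)}$, so we may put
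\[ \lambda=\frac{1}{p^{a+e}\wp(t^3f_0)}\ \lim_s\ \operatorname{inv}_s\circ\lambda_s\circ t^2f_0. \]
For fixed $s$, the term in this limit factors through finite groups. It therefore commutes with the limit in $j$, and elements of $\TT$ may be replaced by genuine Hecke operators. Thus (i) follows from Theorem \ref{thm:ERL}. For (ii), note that each map $\mathcal M\to\cO_{\Cp}/p^s$ extends equivariantly to $\mathcal M\hot\cO_{\Cp}$.
\end{proof}

\subsection{An affinoid Hecke algebra}\label{ss:aff}
The sheaves $\cL_k/p$ are all sums of copies of $\cO/p(3)$, and $H^3(\cL_k)/p$ injects into $H^3(\cL_k/p)$. So an open ideal $J\subset\TT$ satisfies $J\MM\subset p\MM$, and the image of $\Gamma_S$ on $\MM$ is virtually pro-$p$. (Compare the analyticity of Hecke actions in \cite{Pan20}.)

The image $\TT_0$ of $\TT$ in $\End(\MM)$ is thus semi-local. It embeds in the product of the fields of the good eigensystems, and is topologically generated by the coefficients of a continuous determinant of $\Gamma_S$. Hence it is Noetherian \cite[\S3]{Che}. The affinoid algebra $\TT_0\langle J/p\rangle[1/p]$ acts on $\MM[1/p]$. Let $\cT$ be its image.

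Suppose now that $\theta(\fz)\ne0$ for some cycle $\fz$. Then $T\mapsto\lambda(Ty(\fz))/\theta(\fz)$ is continuous on $\cT$, and agrees with $\wp$ on a dense subalgebra. So $\wp$ extends to a point of $\cT$. For $\ell\equiv1\bmod N$, the operator $Q_\ell(0)$ acts on $M_{k(s)}$ by $\ell^{4k(s)+6}$, which tends to $\ell^2$. Hence $\wp(Q_\ell(0))=\ell^2$, which shows that $i=0$.

\section{The Kolyvagin system argument}\label{sec:KS}

From now on $T=T_pA\otimes\cO(\chi^{\pm1})$ and $V=T[1/p]$.

\subsection{Ultraprimes}
An \emph{ultraprime} $\ell$ is a sequence of primes $\ell_j\notin S$ such that $\ell_j\equiv1\bmod p^j$, and $-1$ and the primes in $S$ are $p^j$-th powers modulo $\ell_j$. It comes with surjections $(\ZZ/\ell_j)^\times\to\ZZ/p^j$. These define a character $\psi_\ell:{}^*\Gamma\to\Zp$ of the ultrapower ${}^*\Gamma$ of $\Gamma$. We fix a Frobenius element $\Fr_\ell\in{}^*\Gamma$ and an inertia element $\sigma_\ell\in{}^*\Gamma$, on which the $j$-th surjection takes the values $0$ and $1$ respectively. A finite set of ultraprimes is \emph{split} if $\ell'_j$ is a non-zero $p^j$-th power modulo $\ell_j$, for all distinct members $\ell,\ell'$ and for $j$ in a set belonging to the ultrafilter.

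Let $\fm$ be a finite set of ultraprimes, and $W$ a finite $p$-power torsion module for $\Gamma_S\times\Zp^{\fm}$. The patched cohomology $H^i(\fm,W)$ is the ultraproduct of the Galois cohomology groups with ramification allowed at $S$ and at the $\ell_j$. These groups have bounded order. We extend the definition to compact modules by inverse limits, and then invert $p$. Long exact sequences, the Euler characteristic formula and Poitou--Tate duality all pass to the limit \cite[\S2]{Swe}. Classes in $H^1$ are represented by cocycles on ${}^*\Gamma$, and a class is zero if its cocycle is a coboundary.

Suppose that $W$ is free of rank $4$ over a ring $R$ and unramified at $\ell$, and that the kernel and cokernel of $\Fr_\ell-1$ are free of rank one. Then the local $H^1$ at $\ell$ is free of rank $2$, with coordinates
\[ \fin_\ell(\kappa)=\adj(1-\Fr_\ell)\,\kappa(\Fr_\ell),\qquad \sing_\ell(\kappa)=\kappa(\sigma_\ell). \]
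Both take values in $W^{\Fr_\ell=1}$, of which we choose a basis. Given $\fn\subset\fm$, we put
\[ (u_\ell,v_\ell)=(\fin_\ell,\sing_\ell)\ \text{ for }\ell\in\fn,\qquad (u_\ell,v_\ell)=(\sing_\ell,\fin_\ell)\ \text{ for }\ell\notin\fn. \]

\subsection{The determinantal identity}
Call $\fm$ \emph{admissible} if it is split and each $\Fr_\ell$ acts on $T$ as $\tau$. Let $\Sel^\fm(V)\subset H^1(\fm,V)$ be the subspace of classes which lie in $H^1_{\mathrm f}$ at $p$. No condition is needed at the other primes of $S$, where $V$ has no cohomology. The Euler characteristic formula gives $\dim\Sel^\fm(V)\ge\#\fm$.

For $\fd\subset\fm$, put $\cO_\fd=\cO[X_\ell:\ell\in\fd]/(X_\ell^2)$ and $X_\fd=\prod_{\ell\in\fd} X_\ell$. We send $[\sigma]$ to $\prod(1+\psi_\ell(\sigma)X_\ell)$. The elements $\sum\sigma(\theta_{d_j})[\sigma]^{-1}$, for $d_j=\prod_{\ell\in\fd}\ell_j$, are bounded by Theorem \ref{thm:ERL}. Their limit vanishes modulo each $X_\ell$, by Proposition \ref{prop:interp}, because the Euler factor at $\ell_j$ tends to $0$. So the limit is $\delta_\fd X_\fd$ for some $\delta_\fd\in L$. Note that $\delta_\varnothing=\theta_1$.

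\begin{theorem}\label{thm:key}
Let $\fn\subset\fm$ be admissible, and suppose that $u:\Sel^\fm(V)\to L^\fm$ is injective. Define the matrix $B$ by $v=Bu$. Then for all $\fd\subset\fm$,
\[ \delta_\fd=\det(-B_{\fd\sd\fn})\,\delta_\fn, \]
where $B_{\fd\sd\fn}$ is the principal submatrix indexed by the symmetric difference.
\end{theorem}

The proof fills the rest of this section. We may assume that $\fm\ne\varnothing$ and that some cycle has non-zero period, since otherwise there is nothing to prove.

Fix $\gamma\in\Gamma''$ with $\det(1-\gamma\mid V)\ne0$. For each $\ell\in\fm$, choose a further ultraprime $q(\ell)$ whose Frobenius acts on $T$ as $\gamma$, and such that $\psi_{q(\ell)}(\Fr_{\ell'})$ is $1$ for $\ell'=\ell$ and $0$ for the other $\ell'\in\fm$. To find it, apply Chebotarev's theorem to $\gamma\sigma_\ell$ in the relevant Kummer extensions. Let $\fq$ be the set of these ultraprimes. We allow ramification at $\fq$ from now on, without recording it in the notation. This does not change $H^1(\fm,V)$, since $V$ has no local cohomology at $\fq$.

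\subsection{Derivative classes in regular weight}\label{ss:der}
Let $x$ be good, with $V_x$ defined over a finite extension $L'/L$. Let $R$ be a finite local $L'$-algebra with residue field $L'$. Let $W$ be the twist of $V_x\otimes R$ by a continuous character of $\Zp^\fq$, and $\bar W$ its reduction. The twist is trivial at $p$. Let $H^{\mathrm g}$ be the kernel of $H^1(\Qp,W)\to H^1(\Qp,W\otimes\Cp)$, and let $\cS^\fd\subset H^1(\fd,W)$ consist of the classes which lie in $H^{\mathrm g}$ at $p$.

Call a set of ultraprimes \emph{$W$-admissible} if it is split and disjoint from $\fq$, and for each member $\ell$ the module $W/(\Fr_\ell-1)$ is free of rank one and $\Fr_\ell$ has non-zero image in $\Zp^\fq$. A \emph{Kolyvagin system} is a collection of classes $\kappa_\fd\in\cS^\fd$, indexed by such sets, with
\begin{equation}\label{eq:KS}
\fin_\ell(\kappa_\fd)=0,\qquad\sing_\ell(\kappa_\fd)=\fin_\ell(\kappa_{\fd\setminus\ell})\qquad(\ell\in\fd).
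\end{equation}

Let $T_x\subset V_x$ be a lattice in which Theorem \ref{thm:LSZ} holds, and put $\mathbf W=T_x[[\Zp^\fq]]$. By Shapiro's lemma, the classes $z_{m,x}$ with conductors given by $\fq\cup\fd$ patch to a class $\mathbf z_\fd\in H^1(\fd,\mathbf W\otimes\cO_\fd)$. Here $\sigma$ acts on the coefficient rings by $[\sigma]^{-1}$.

\begin{lemma}\label{lem:der}
The image of $\mathbf z_\fd$ in $H^1(\fd,W\otimes\cO_\fd)$ is $X_\fd\kappa_\fd$, for a Kolyvagin system $\kappa$.
\end{lemma}

\begin{proof}
As $\fd$ is split and $\ell_j\to1$, the norm relation reads $\mathbf z_\fd\equiv P\,\mathbf z_{\fd\setminus\ell}\bmod X_\ell$, with $P=\det(1-\Fr_\ell\mid\mathbf W)$. The element $P$ maps to $0$ in $R$. Since $\bar W$ has no invariants, the image of $\mathbf z_\fd$ is $X_\fd\kappa_\fd$ for a unique $\kappa_\fd$. This class lies in $\cS^\fd$ by Theorem \ref{thm:LSZ}, because $p$ splits completely in all the fields involved.

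By purity, the $j$-th class in the sequence is unramified above $\ell_j$ over its field of definition. So, locally at $\ell_j$, it is in the image of the norm element of the inertia group $\ZZ/p^j$. This norm element tends to $0$ in $\cO_\fd$. Hence $\mathbf z_\fd$ has a cocycle $z$ with $z(\Fr_\ell)=z(\sigma_\ell)=0$.

Let $z'$ be a cocycle for $\mathbf z_{\fd\setminus\ell}$, and write $z\equiv Pz'+\partial w\bmod X_\ell$. Evaluating at $\Fr_\ell$ gives $(1-\Fr_\ell)w=Pz'(\Fr_\ell)$. Since $\Fr_\ell$ is non-zero in $\Zp^\fq$, the operator $1-\Fr_\ell$ is injective on $\mathbf W$. So $w=\adj(1-\Fr_\ell)z'(\Fr_\ell)$. After specialising to $W$, the cocycle $(z-\partial w)/X_\ell$ represents $X_{\fd\setminus\ell}\kappa_\fd$. It takes the value $0$ at $\Fr_\ell$ and the value $w$ at $\sigma_\ell$. This is \eqref{eq:KS}.
\end{proof}

\subsection{Rigidity}

\begin{lemma}\label{lem:cheb}
Let $\fm'$ be non-empty and $W$-admissible. Given finitely many non-zero classes in $H^1(\fm',\bar W)$ and $H^1(\fm',\bar W^*(1))$, there is a new ultraprime $\ell'$, with $\fm'\cup\ell'$ still $W$-admissible, at which they all have non-zero localisation.
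\end{lemma}

\begin{proof}
Let $\mathcal K_j$ be the field generated by the fields of degree $p^j$ and conductor $\ell_j$ for $\ell\in\fm'$, and by all the $p^j$-th roots of $-1$, of the primes in $S$, and of these $\ell_j$. Let $\Gamma_1\subset{}^*\Gamma$ be the kernel of the map to $\GL(V_x)\times\Zp^\times\times\Zp^\fq$, and let $\Gamma_2\subset\Gamma_1$ be the subgroup fixing the $\mathcal K_j$.

We claim that a class $\kappa$ which vanishes on $\Gamma_2$ is zero. The group $\Gamma_1/\Gamma_2$ has a two-step filtration, on whose graded pieces the derived group of ${}^*\Gamma$ acts trivially. This derived group has no invariants on $\bar W$ or its dual. So $\kappa$ vanishes on $\Gamma_1$, and factors through the $p$-adic Lie group ${}^*\Gamma/\Gamma_1$. It is continuous there: otherwise a diagonal sequence would give an element of $\Gamma_1$ on which it is non-zero. The Lie group is the product of $\Zp^\fq$ with a group whose Lie algebra is reductive and acts semisimply without invariants. So its cohomology vanishes, which proves the claim.

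By irreducibility, $\kappa(\Gamma_2)$ therefore spans the coefficient module, for each of the given classes. Fix $\ell\in\fm'$. The $g\in\Gamma_2$ for which $\kappa(\Fr_\ell g)$ lies in the image of $\Fr_\ell-1$ form at most one coset of a subgroup of infinite index. Finitely many such cosets cannot cover $\Gamma_2$, so we may choose $g$ outside all of them.

The element $\Fr_\ell$ fixes the $\mathcal K_j$. This is because $\fm'$ is split, and because the field of degree $p^j$ and conductor $\ell_j$ is locally generated by $\ell_j^{1/p^j}$. So it suffices to take $\ell'_j$ with Frobenius sufficiently close to the $j$-th component of $\Fr_\ell g$.
\end{proof}

\begin{proposition}\label{prop:rigid}
Suppose that $\fm$ is $W$-admissible, and that $H^+\subset H^{\mathrm g}\subset H^1(\Qp,W)$ are free direct summands of ranks $2$, $3$ and $4$. Choose an isomorphism $e:H^{\mathrm g}/H^+\to R$. Suppose that
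\begin{equation}\label{eq:inj}
(\loc_p,u):H^1(\fm,W)\to H^1(\Qp,W)/H^+\oplus R^\fm
\end{equation}
is injective. Then $v=ae+Bu$ on $\cS^\fm$, for a unique vector $a$ and matrix $B$ over $R$. Every Kolyvagin system satisfies $e(\kappa_\fd)=\det(-B_{\fd\sd\fn})\,e(\kappa_\fn)$ for $\fd\subset\fm$.
\end{proposition}

\begin{proof}
The map \eqref{eq:inj} remains injective for any $W$-admissible $\fm'\supset\fm$. The group $H^2(\fm',W)$ maps onto the sum of the local $H^2$, so $H^1(\fm',W)$ has length at least that of $R^{2+\#\fm'}$. Thus the map is bijective, and $(e,u):\cS^{\fm'}\cong R\oplus R^{\fm'}$. This defines $a$ and $B$, compatibly as $\fm'$ grows. The same holds for $\bar W$, which embeds in $W$.

For $\fd\subset\fm'$ put $\fe=\fd\sd\fn$. Define $K_\fd\in\cS^{\fm'}$ by
\[ e(K_\fd)=\det(-B_\fe),\qquad u_\fe(K_\fd)=\adj(-B_\fe)\,a_\fe,\qquad u_\ell(K_\fd)=0\quad(\ell\notin\fe). \]
For $\ell\in\fe$ we have $v_\ell(K_\fd)=0$, and Cramer's rule gives $u_\ell(K_\fd)=v_\ell(K_{\fd\sd\ell})$. These identities say that $K_\fd\in\cS^\fd$ and that \eqref{eq:KS} holds. So $\kappa-e(\kappa_\fn)K$ is a Kolyvagin system, indexed by the $\fd$ with $\fd\cup\fm$ $W$-admissible, and it vanishes at $\fn$. We must show that it is zero.

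If it is not, take the largest power of the maximal ideal which contains all its coordinates. A suitable linear functional on the corresponding graded piece gives a non-zero Kolyvagin system for $\bar W$ which vanishes at $\fn$. So we may assume that $R$ is a field.

Call $\fn'$ a \emph{core vertex} if the common kernel of the $\fin_\ell$, for $\ell\in\fn'$, is a line in $\cS^{\fn'}$. The set $\fn$ is a core vertex. Suppose that $\kappa_\fd\ne0$ and $\kappa_{\fn'}=0$, where $\fn'$ is a core vertex and $\fm'=\fm\cup\fd\cup\fn'$ is $W$-admissible. Choose such a pair with $\fd\sd\fn'$ as small as possible, and pick $\ell\in\fd\sd\fn'$.

If $\loc_\ell\kappa_\fd\ne0$, then \eqref{eq:KS} gives $\kappa_{\fd\sd\ell}\ne0$, contradicting minimality. So $\kappa_\fd$ is killed by $1+\#\fm'$ local coordinates: both of those at $\ell$, and the one prescribed by $\fd$ at each other member of $\fm'$. As $\dim\cS^{\fm'}=1+\#\fm'$, these coordinates satisfy a linear relation on $\cS^{\fm'}$. By Poitou--Tate duality, the relation is given by pairing with a non-zero class $\kappa^*\in H^1(\fm',W^*(1))$ which satisfies the dual local conditions outside $\fm'$.

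Apply Lemma \ref{lem:cheb} to $\kappa_\fd$, to $\kappa^*$, and to a generator of the line at $\fn'$. Then $\sing_{\ell'}(\kappa_{\fd\cup\ell'})\ne0$, so $\kappa_{\fd\cup\ell'}$ pairs non-trivially with $\kappa^*$ at $\ell'$. By global reciprocity it has non-zero localisation at $\ell$. Hence $\kappa_{(\fd\cup\ell')\sd\ell}\ne0$. On the other hand, $\sing_{\ell'}$ is injective on the common kernel of the finite coordinates in $\cS^{\fn'\cup\ell'}$. So $\fn'\cup\ell'$ is a core vertex, and $\kappa_{\fn'\cup\ell'}=0$ by \eqref{eq:KS}. This again contradicts minimality.
\end{proof}

\subsection{Proof of Theorem \ref{thm:key}}

\emph{Step 1: the twisted family.} Let $\tau_\ell\in\Gamma_S$ be the limit of $\Fr_\ell$. It has the eigenvalue $1$ at $\wp$, but perhaps not on the rest of $\cT$. We therefore adjoin an eigenvalue. The algebra
\[ \TT_1=\TT_0[\alpha_\ell:\ell\in\fm]/(Q_{\tau_\ell}(\alpha_\ell)) \]
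is finite and free over $\TT_0$, and $\wp$ extends to it by $\alpha_\ell\mapsto1$. Let $\TT'$ be the local factor through which $\wp$ factors. In $\TT'$ the $\alpha_\ell-1$ are topologically nilpotent. Put $\cT'=\cT\otimes_{\TT_0}\TT'$ and $\MM'=\MM\otimes_{\TT_0}\TT'$. Let $R=\cT'[1/f]$, where $f$ is a multiple of $f_0$ with $\wp(f)\ne0$. We shall replace $f$ by such a multiple finitely many times.

Let $\cB$ be the image of $\cT[1/f_0]\otimes\cO[[\Gamma_S]]$ in $\End(\MM[1/pf_0])$. Cramer's rule for the trace form, checked at each good $x$, shows that $\cB$ is free on $g_1,\dots,g_{16}$. Its fibre at $\wp$ is $\End(V)$, so we may assume that $\cB_R$ is an Azumaya algebra. Each $\tau_\ell-\alpha_\ell$ has determinant $0$, and has rank $3$ at $\wp$. So we may assume that it has constant corank one. Then $\VV=\cB_R/\cB_R(\tau_\ell-\alpha_\ell)$, for any one $\ell$, may be assumed free of rank $4$, and $\cB_R=\End_R(\VV)$. By Morita equivalence,
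\[ \MM'[1/pf]=\VV\otimes_RM^\circ \]
for an $R$-module $M^\circ$. For good $x$ put $R_x=R/xR$, a finite product of finite local $L$-algebras. The $x$-component of $\MM'$ gives a free $R_x$-module $M_x^\circ$, and $M^\circ\to\prod_xM_x^\circ$ is injective. (The algebras $\cT'/x$ have bounded rank over $\cT/x$, so a single power of $f$ kills all their $f$-power torsion.)

Let $\mathbb W$ be the twist of $\VV$ by $\prod_\ell\alpha_\ell^{-\psi_{q(\ell)}}$. Then $\Fr_\ell$ acts on $\mathbb W$ as $\alpha_\ell^{-1}\tau_\ell$, so $\fin_\ell$ and $\sing_\ell$ are defined over $R$. The fibre of $\mathbb W$ at $\wp$ is $V$. Its specialisation to a local factor of $R_x$ is a module $W$ as in \S\ref{ss:der}, for which $\fm$ is $W$-admissible.

\emph{Step 2: the local condition.} The matrix coefficients of $\VV$ are fixed $R$-linear combinations of the functions $g\mapsto\tr(gg_i)$. So $\VV=\VV^\circ[1/f]$ for a finite $\cT'$-module $\VV^\circ$ with continuous Galois action.

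The cohomology of $\Gal(\Qb_p/\Qp)$ is computed by a resolution of $\Zp$ by finite free modules over the completed group ring. Since $H^0(\Qp,V)=H^2(\Qp,V)=0$, we may assume that $\mathbf H=H^1(\Qp,\VV^\circ)[1/f]$ is free of rank $4$ and commutes with tensor products. In particular,
\[ H^1(\Qp,\MM')[1/pf]=\mathbf H\otimes_RM^\circ. \]

Put $\mathbf C=H^1(\Qp,\VV^\circ\hot\Cp)$. Apply Sen's decompletion \cite{Sen} to the Banach algebra $\End(\VV^\circ)$. It shows that over a large finite Galois extension $F'/\Qp$, the cohomology of $\VV^\circ\hot\Cp$ is computed by a two-term complex with both terms $\VV^\circ\otimes F'$, compatibly with quotients by ideals of $\cT'$. So $\mathbf C$ is finite over $\cT'$, and its formation commutes with such quotients.

At $\wp$, the map $\mathbf H\to\mathbf C[1/f]$ is the dual exponential of $V$. It is onto a plane, with kernel $H^1_{\mathrm f}(\Qp,V)$. By Nakayama's lemma, we may assume that two basis vectors of $\mathbf H$ generate $\mathbf C[1/f]$. Correcting the other two, we obtain a free rank two summand $\mathbf H^+\subset\mathbf H$ which maps to zero in $\mathbf C[1/f]$ and lifts $H^1_{\mathrm f}(\Qp,V)$. At a good $x$, the weight $0$ occurs exactly once, so $\mathbf C\otimes R_x$ is free of rank one. Thus $H^{\mathrm g}$ is free of rank $3$ there, and contains the specialisation of $\mathbf H^+$.

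\emph{Step 3: the matrix $B$ in the family.} Let $\Lambda_0$ be the completed group ring of the product of $\Zp^\fq$ with the image of $\Gamma_S$ on $\MM$. It has finitely many simple modules, by \S\ref{ss:aff}. At level $j$, cocycles are homomorphisms out of the augmentation ideal. After base change to finite quotients of $\Lambda_0$, this ideal needs a bounded number of generators, because the spaces of cocycles with values in simple modules have bounded dimension. In the limit, patched cocycles are the homomorphisms out of a finitely generated $\Lambda_0$-module $I$, which maps to $\Lambda_0$. Put
\[ \mathbf X=\ker(\mathbb W^\vee\otimes_{\Lambda_0}I\to\mathbb W^\vee). \]
The map here is onto, as no fibre of $\mathbb W$ has invariants. So $\mathbf X$ is a finite $R$-module, and $H^1(\fm,\mathbb W\otimes\mathcal M)=\Hom_R(\mathbf X,\mathcal M)$ for all $R$-modules $\mathcal M$ of finite length.

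The $u_\ell$, the $v_\ell$, and the two coordinates of $\loc_p$ modulo $\mathbf H^+$ are elements of $\mathbf X$. By hypothesis, the $u_\ell$ and these two coordinates generate $\mathbf X$ at $\wp$. So we may assume that they generate $\mathbf X$. Then \eqref{eq:inj} is injective over every $R_x$. Expressing the $v_\ell$ in terms of these generators gives a matrix $\mathbf B$ over $R$. It specialises to $B$ at $\wp$, and to the matrix of Proposition \ref{prop:rigid} over each local factor of each $R_x$.

\emph{Step 4: passing to the limit.} For $\fd\subset\fm$, let $\fz_j^\sigma$ be the cycles cut out from $\fz_m$, for $m$ the $j$-th conductor given by $\fq\cup\fd$. Here $\sigma$ runs over $(\ZZ/p^j)^{\fq\cup\fd}$, with its coordinates lifted to integers. Put
\[ y_\fd=\lim_j\sum_\sigma y(\fz_j^\sigma)\otimes\prod_{\ell\in\fm}\alpha_\ell^{-\psi_{q(\ell)}(\sigma)}\prod_{\ell\in\fd}(-\psi_\ell(\sigma))\ \in H^1(\Qp,\MM'). \]
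At each $x$, the components of $y_\fd$ are the localisations at $p$ of classes $\kappa_\fd$ as in Lemma \ref{lem:der}. By Proposition \ref{prop:rigid} and the injectivity in Step 1,
\begin{equation}\label{eq:plus}
y_\fd-\det(-\mathbf B_{\fd\sd\fn})\,y_\fn\in\mathbf H^+\otimes_RM^\circ.
\end{equation}

Extend $\lambda$ to $H^1(\Qp,\MM')\subset H^1(\Qp,\MM)\otimes\TT_1$ by applying it to the coefficient of $1$ in the basis of monomials in the $\alpha_\ell-1$. Proposition \ref{prop:lambda}(i) gives
\begin{equation}\label{eq:value}
\lambda(T'y_\fd)=\wp(T')\det(1-\gamma\mid V)^{\#\fq}\,\delta_\fd
\end{equation}
for $T'\in\TT'$. The determinants are the limits of the Euler factors at $\fq$ in Proposition \ref{prop:interp}. As $\lambda$ is bounded, \eqref{eq:value} holds for all $T'\in\cT'$.

Multiply \eqref{eq:plus} by a large power of $pf$. The result is a finite sum of classes $\varphi_*u$, where $\varphi$ maps a stable lattice $\mathcal M\subset\VV^\circ$ equivariantly to $\MM'$, and $u$ vanishes in $H^1(\Qp,\mathcal M\hot\cO_{\Cp})$. By Proposition \ref{prop:lambda}(ii), it is killed by $\lambda$. Since $\wp(f)$ and $\det(1-\gamma\mid V)$ are non-zero, \eqref{eq:value} now gives the theorem.\qed

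\section{Application to the Birch--Swinnerton-Dyer conjecture}

\subsection{Choosing the primes}
Let $\bar V$ denote either $V$ or, if $p$ is large, $T/\varpi$. We give it the local conditions induced by $H^1_{\mathrm f}(-,V)$; a superscript $\fm$ relaxes them at $\fm$. By the Greenberg--Wiles formula, $\Sel(\bar V)$ and $\Sel(\bar V^*(1))$ have the same dimension. Call an admissible set $\fn$ \emph{basic} for $\bar V$ if both these groups map isomorphically to the sum of the unramified cohomology groups at $\fn$.

\begin{lemma}\label{lem:basic}
For every admissible $\fd$ there is a basic $\fn$, disjoint from $\fd$, with $\fd\cup\fn$ admissible. If $\fn$ is basic and $\fm\supset\fn$ is admissible, then Theorem \ref{thm:key} applies. For $\bar V=V$ we have $B_\fn=0$. For $\bar V=T/\varpi$, the map $u:\Sel^\fm(T)\to\cO^\fm$ is an isomorphism, $B$ is integral, and $B_\fn\equiv0\bmod\varpi$.
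\end{lemma}

\begin{proof}
Let $\Gamma_0$ be the kernel of $\Gamma''$ on $T$. The group $\Gamma''/\Gamma_0$ has no cohomology with coefficients in $\bar V$: its Lie algebra is semisimple without invariants, and for large $p$ it contains $-1$. So a non-zero class $\kappa\in H^1(\QQ,\bar V)$ is non-zero on $\Gamma_0$, and $\kappa(\Gamma_0)$ spans $\bar V$. The $g\in\Gamma_0$ with $\kappa(\tau g)\in(\tau-1)\bar V$ form at most one coset of a subgroup of index at least $3$. The same holds for $\bar V^*(1)$.

So, given a non-zero class in each Selmer group, some $g$ avoids both cosets. Since $\tau g$ fixes every metabelian field, we can adjoin to any admissible set an ultraprime whose Frobenius tends to $\tau g$. Both classes are non-zero at it. Repeating this for the kernels of localisation produces $\fn$.

For basic $\fn$, Poitou--Tate duality gives $\Sel^\fn(\bar V)=\Sel(\bar V)$. So $u$ is injective on $\Sel^\fm(\bar V)$, and the $v_\ell$ with $\ell\in\fn$ vanish on $\Sel^\fn(\bar V)$. This settles the case $\bar V=V$. In the other case, it remains to note that $\Sel^\fm(T)$ is free of rank at least $\#\fm$, and that $\Sel^\fm(T)/\varpi$ injects into $\Sel^\fm(T/\varpi)$.
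\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}
By Proposition \ref{prop:interp} we have $\theta_1\ne0$. If $\fn$ is basic for $\bar V$, Theorem \ref{thm:key} gives
\[ \theta_1=\det(-B_\fn)\,\delta_\fn. \]
For $\bar V=V$ we have $B_\fn=0$, so $\fn$ is empty. Thus $\Sel(V)=\Sel(V^*(1))=0$, for every $p$ and every embedding $\Qb\hookrightarrow\Cp$.

For almost all $p$, Lemma \ref{lem:data} lets us assume that $\delta_\fn/\theta_1$ is integral. Taking $\bar V=T/\varpi$, we have $B_\fn\equiv0\bmod\varpi$, so again $\fn$ is empty. Hence the Selmer groups of $A[p^\infty]\otimes\chi$ and $A[p^\infty]\otimes\chi^{-1}$ are finite for all $p$, and zero for almost all $p$.

Restriction maps the second of these to the $\chi$-part of $\Sel_{p^\infty}(A/\QQ(\mu_{N_\chi}))$. The cokernel is finite, and is killed by a power of the degree of this field. So the $\chi$-part of $\bigoplus_p\Sel_{p^\infty}$ is finite, and the theorem follows from the descent sequence.\qed

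\subsection{Proof of Theorem \ref{thm:A}}
Take $\chi=1$ and $\Omega=(p^a\cZ)^{-1}$. The element $u_m$ is $p$-integral with augmentation $1$, so it is a unit in the $p$-adic group ring of $(\ZZ/p^j)^i$. By Proposition \ref{prop:interp}, $\Theta_m$ is a unit multiple of $p^a\sum\sigma(\theta_m)[\sigma]^{-1}$, up to inversion on the group. So $\Theta_m$ is algebraic, and it is $p$-integral by Theorem \ref{thm:ERL}.

For $m\in\mathcal N_j$ the Euler factors at $m$ vanish modulo $p^j$. So the image of $\Theta_m$ modulo $p^j$ and the $X_\ell^2$ is $\delta_m\prod X_\ell$, and multiplying $\Theta_m$ by a unit does not change the valuation of $\delta_m$. A sequence of integers $m_j\in\mathcal N_j$ with $i$ prime factors gives an admissible set of size $i$. Conversely, an admissible set gives elements of every $\mathcal N_j$. It follows that
\[ \partial_i=a+\min\{v_p(\delta_\fd):\fd\text{ admissible},\ \#\fd=i\}. \]

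Let $\fd$ be admissible, and choose $\fn$ basic for $V$ as in Lemma \ref{lem:basic}. Then $\#\fn=r$ and $\delta_\fd=\det(-B_{\fd\cup\fn})\delta_\fn$. If $\#\fd<r$, the determinant vanishes, because the matrix contains the $r\times r$ block $B_\fn=0$. If $\delta_\fd\ne0$, then $\delta_\fn\ne0$. This proves the first assertion and (i).

Now let $p$ be large, and use sets which are basic for $T/\varpi$. They have $r''=\dim\Sel_p(A/\QQ)$ elements. As $B$ is integral, we have $v_p(\delta_\fd)\ge v_p(\delta_\fn)$ whenever $\fn$ is basic and $\fd\cup\fn$ is admissible. The proof of Lemma \ref{lem:basic} gives a basic set which is compatible in this sense with each of two given ones. So $\mu=v_p(\delta_\fn)$ is the same for all basic $\fn$. It is the minimum of all the $v_p(\delta_\fd)$, and it is finite by hypothesis.

The group $\Sel^\fn(T)\otimes\Qp/\Zp$ is a divisible subgroup of $\Sel^\fn(V/T)$ with the same $\varpi$-torsion, so the two are equal. Hence
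\[ \Sel_{p^\infty}(A/\QQ)\otimes\cO\cong\ker\bigl(B_\fn:(L/\cO)^\fn\to(L/\cO)^\fn\bigr). \]
The Weil pairing makes the local Tate pairing at $\ell\in\fn$ symmetric, and the kernels of $\fin_\ell$ and $\sing_\ell$ are isotropic. By global reciprocity, $B_\fn$ becomes skew-symmetric after its rows are scaled by units. So its elementary divisors are $0$, taken $r$ times, and $p^{e_1},p^{e_1},p^{e_2},p^{e_2},\dots$, with $e_1\ge e_2\ge\dots\ge e_{(r''-r)/2}\ge1$. Let $F_i$ be the valuation of the ideal of $(r''-i)$-minors of $B_\fn$. It depends only on the Selmer group. We have $F_i>0$ for $i<r''$, and $F_{r+2b}=2\sum_{i>b}e_i$.

Let $\#\fd=i\le r''$, and take $\fn$ disjoint from $\fd$. Expand $\det B_{\fd\cup\fn}$ along the columns in $\fn$. Each minor which appears contains at least $r''-i$ rows of $B_\fn$. So $v_p(\delta_\fd)\ge\mu+F_i$. In particular $r'=r''$.

Conversely, a non-zero skew-symmetric matrix over $\cO$ has a principal $2\times2$ block containing an entry of least valuation. The Schur complement of this block is again integral and skew-symmetric. By induction, for $i=r+2b\le r''$, some principal minor of $B_\fn$ of size $r''-i$ has valuation $F_i$. Write this minor as $\det B_{\fn\setminus\fd}$. Then $\#\fd=i$, and $v_p(\delta_\fd)=\mu+F_i$ by Theorem \ref{thm:key}. Therefore
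\[ \partial_{r+2b}=a+\mu+2\sum_{i>b}e_i\qquad(0\le 2b\le r'-r), \]
which proves (ii).\qed

\end{document}
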